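# Uniform regularity and long wave limits for water waves with surface tension over a rough bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study capillary–gravity water waves over a periodic bottom whose height and period are comparable to the depth. The bottom may be discontinuous. For prepared data, we prove that long waves exist on their nonlinear time scale and follow a homogenized shallow water system, in two and three dimensions. In two dimensions we also justify the Korteweg–de Vries approximation. Every spatial derivative sees the bottom, so the energy estimates use time derivatives only. Spatial regularity is then recovered from the boundary conditions, following an idea of Elgindi and Lee.

## 1. Introduction

Long wave limits of the water-wave problem are well understood when the bottom is flat or varies only on the scale of the waves. The shallow water equations were justified by Kano and Nishida [12] for analytic data, and by Alvarez-Samaniego and Lannes [2] and Iguchi [11] in Sobolev spaces. The KdV limit is due to Craig [6] and, with surface tension, to Schneider and Wayne [19]. Mésognon-Gireau [15] treated bottoms of large amplitude that are still smooth and slowly varying. See [13] for a survey.

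Much less is known when the bottom varies on the scale of the depth. Rosales and Papanicolaou [17] formally derived a KdV equation with homogenized coefficients, and Craig, Guyenne, Nicholls and Sulem [7] extended that analysis. Craig, Lannes and Sulem [8] studied the shallow water regime with small periodic roughness. They proved consistency of their approximation away from resonances, but not that true solutions follow it. Rigorous KdV results in periodic media concern model equations [3, 5]. Local existence holds over arbitrary bottoms [1], but on too short a time. To our knowledge, neither limit has been proved for the full equations over such a bottom.

In this paper we prove both limits when surface tension is present. Let $\varepsilon$ be the ratio of depth to wavelength. A current over a rough bottom creates surface ripples that do not shrink with $\varepsilon$ relative to the wave. So spatial derivatives of the solution are not small, whereas time derivatives gain a factor $\varepsilon$.

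Elgindi and Lee [10] met a comparable obstruction in the inviscid limit, where the boundary layer rules out normal derivatives. They observed that, with surface tension, a time derivative controls $3/2$ derivatives of the surface through the Dirichlet–Neumann operator. They also removed the worst commutator at the pure time-derivative level by integrating by parts in time. Our stability theorem is built on these two observations. Time-differentiated energies were also used by Dafermos and Hrusa [9], and for water waves in [15, 18]. Rousset and Tzvetkov [18] measure errors with the Hessian of the Hamiltonian, as we do. The two-scale expansion is the classical one [4].

### 1.1. The water-wave equations

Let $d\in\{1,2\}$ and $g,\sigma>0$. The depth is a lower semicontinuous function $b:\mathbb R^d\to[1,b_+]$, and the fluid occupies $\{-b(x)<y<\eta(t,x)\}$. The potential $\phi$ is the variational solution of $\Delta\phi=0$ with $\phi=\psi$ on the surface and no flux through the bottom. With $G(\eta)\psi=(\phi_y-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$, the equations are

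$$
\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t+g\eta-\sigma\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+\frac{|\nabla\psi|^2}2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=0 .
\end{aligned}\tag{1.1}
$$

### 1.2. Parametrization to a fixed domain

Let $\mathcal O=\{-b(x)<y<0\}$ and $S=\{-\frac12<y<0\}$. Fix smooth functions $\varrho(y)$ and $w(y)\ge0$ that vanish for $y<-\frac14$, with $\varrho(0)=1$ and $\int_{-1}^0w=1$. For small $\eta$ set

$$\varphi(x,y)=\phi\big(x,y+\varrho(y)\eta(x)\big),\qquad U=(\eta,\varphi),\qquad \mathcal DU=(\eta,\nabla\eta,\nabla_x\varphi,\varphi_y).$$

The total energy is $\int_{\mathcal O}e(\mathcal DU)$, where $J=1+\varrho'\eta$ and

$$e=\frac J2\Big|\nabla_x\varphi-\frac{\varrho\varphi_y}{J}\nabla\eta\Big|^2+\frac{\varphi_y^2}{2J}+w\Big(\frac g2\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big).$$

We regard $e$ as a function of $\xi=\mathcal DU$, suppress its dependence on $y$, and denote $\xi$-derivatives by primes. Write $e=e_0+e_*$, with $e_0$ the quadratic part. Then $e_*=O(|\xi|^3)$, and $e_*$ vanishes for $y<-\frac14$.

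### 1.3. Functional framework and notations

An underline denotes the trace on $y=0$. For pairs $V=(h,\chi)$ and $W=(\zeta,\omega)$ put

$$(V,W)=\int_{\mathcal O}\nabla\chi\cdot\nabla\omega+\int_{\mathbb R^d}(gh\zeta+\sigma\nabla h\cdot\nabla\zeta),\qquad \mathcal B(V,W)=\int_{\mathbb R^d}(\underline\chi\,\zeta-h\,\underline\omega),$$

and $\|V\|^2=(V,V)$. For $s\ge1$ define

$$\|V\|_s=\|V\|+\|h\|_{H^s}+\|\nabla\chi\|_{H^{s-1}(S)},\qquad |V|_s=\|h\|_{H^s}+\|\nabla\underline\chi\|_{H^{s-3/2}} .$$

Both $\mathcal B$ and $|\cdot|_s$ involve only surface values, so we also apply them to pairs of functions on $\mathbb R^d$. A *test pair* is an element of $H^1(\mathbb R^d)\times H^1(\mathcal O)$. We set $s_k=\frac{11}2-\frac{3k}2$ for $0\le k\le3$.

**Definition 1.** An *approximate solution with defect* $f=(f_1,f_2)$ is a pair $U_a$ such that

$$\mathcal B(\partial_tU_a,W)+\int_{\mathcal O}e'(\mathcal DU_a)\cdot\mathcal DW=\mathcal B(f,W)\tag{1.2}$$

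for all test pairs $W$ with bounded support. We require $U_a$ and $f$ to be smooth in time in all the seminorms $\|\cdot\|_s$ and $|\cdot|_s$ respectively. We put $\mathfrak f(t)=\sum_{k\le3}|\partial_t^kf(t)|_4$.

Now suppose $b$ is periodic with respect to a lattice $\Gamma$. Let $\mathbb T=\mathbb R^d/\Gamma$ and $Q=\mathcal O/\Gamma$. Integrals over $\mathbb T$ and $Q$ are divided by $|\mathbb T|$, and $\langle\cdot\rangle$ is the mean over $\mathbb T$. Let

$$\mathcal X=\{(h,\chi)\in H^1(\mathbb T)\times H^1(Q):\ \langle h\rangle=\langle\underline\chi\rangle=0\}.$$

A *profile* is an element of $\mathcal X$ that is smooth for $-1<y\le0$.

**Definition 2.** For small $p=(\bar\eta,\bar u)\in\mathbb R^{1+d}$, put $\iota p=(\bar\eta,0,\bar u,0)$. Let $V(p)=(h(p),\chi(p))$ be the small profile solving

$$\int_Qe'(\iota p+\mathcal DV(p))\cdot\mathcal DW=0\qquad\text{for all }W\in\mathcal X.\tag{1.3}$$

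The *effective Hamiltonian* is $\bar H(p)=\int_Qe(\iota p+\mathcal DV(p))$.

Thus $V(p)$ describes the steady flow over the bottom with mean level $\bar\eta$ and mean potential gradient $\bar u$. Proposition 13 shows that it exists, that $\bar H$ is strictly convex, and that

$$\bar H(p)=\tfrac g2\bar\eta^2+\tfrac12\mathsf b(\bar\eta)\bar u\cdot\bar u+O(|\bar u|^4).\tag{1.4}$$

Here the effective depth $\mathsf b(\bar\eta)$ is defined by taking $\mathsf b(\bar\eta)\bar u\cdot\bar u$ to be the minimum of $\int|(\bar u,0)+\nabla\chi|^2$ over periodic $\chi$, on the cell filled to level $\bar\eta$.

### 1.4. Main results

The first theorem holds for every bottom, periodic or not. The growth rate of the error is governed by the time derivatives of the background alone.

**Theorem 3 (uniform regularity).** *There are $\delta,C_0>0$, depending only on $g,\sigma,b_+$, with the following property. Let $U_a$ be an approximate solution on $[0,T_*]$ with*

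$$\|\mathcal DU_a\|_{W^{5,\infty}(S)}\le\delta,\qquad\sum_{k=1}^4\|\partial_t^k\mathcal DU_a\|_{W^{5,\infty}(S)}\le\mu\le\delta,\tag{1.5}$$

*where $\mu>0$. Let $(\eta_0,\psi_0)\in H^\infty$ and set*

$$\nu=|(\eta_0,\psi_0)-U_a(0)|_{11/2}+\sup_{[0,T_*]}\mathfrak f+\int_0^{T_*}\mathfrak f\,dt.$$

*If $C_0e^{C_0\mu T_*}\nu\le\mu$, then the solution of (1.1) exists on $[0,T_*]$ and*

$$\sum_{k=0}^3\|\partial_t^k(U-U_a)(t)\|_{s_k}\le C_0e^{C_0\mu t}\nu .$$

The homogenized shallow water system, in the slow variables $T=\varepsilon t$ and $X=\varepsilon x$, is

$$\bar\eta_T+\operatorname{div}_X\partial_{\bar u}\bar H(p)=0,\qquad\Phi_T+\partial_{\bar\eta}\bar H(p)=0,\qquad p=(\bar\eta,\nabla_X\Phi).\tag{1.6}$$

As a system for $p$ it is symmetrizable hyperbolic, so it has local smooth solutions. For a flat bottom it is the classical shallow water system.

**Theorem 4 (shallow water limit).** *Let $b$ be periodic and $d\in\{1,2\}$. There is $\delta_0>0$ such that the following holds. Let $(\bar\eta,\Phi)\in C^\infty([0,T_0];H^\infty)$ solve (1.6) with $|p|\le\delta_0$. Then there are profiles $V_1(X),V_2(X)$, given by linear cell problems, with this property. For small $\varepsilon$, any datum $(\eta_0,\psi_0)\in H^\infty$ with*

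$$\Big|(\eta_0,\psi_0)-\big[(\bar\eta,\varepsilon^{-1}\Phi)+V(p)+\varepsilon V_1+\varepsilon^2V_2\big]_{T=0,\,X=\varepsilon x}\Big|_{11/2}\le\varepsilon^{3/2}$$

*generates a solution of (1.1) on $[0,T_0/\varepsilon]$. On this interval*

$$\|\eta-\bar\eta-h(p)\|_{L^\infty}+\|\nabla\psi-\bar u-(\nabla_x\underline\chi)(p)\|_{L^\infty}\le C\varepsilon,$$

*where $p=(\bar\eta,\bar u)$ is evaluated at $(\varepsilon t,\varepsilon x)$.*

The number $\delta_0$ does not depend on $\varepsilon$, so this is the fully nonlinear regime.

For $d=1$, define $\kappa,\kappa_1\in H^1(Q)$ with $\langle\underline\kappa\rangle=\langle\underline\kappa_1\rangle=0$ by

$$\int_Q(\mathbf e_1+\nabla\kappa)\cdot\nabla\omega=0,\qquad\int_Q(\kappa\mathbf e_1+\nabla\kappa_1)\cdot\nabla\omega=\int_Q(1+\kappa_x)\omega,\tag{1.7}$$

for all $\omega\in H^1(Q)$ with $\langle\underline\omega\rangle=0$. Put $\mathsf k=(g-\sigma\partial_x^2)^{-1}\underline\kappa$ and

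$$\mathsf b=\int_Q(1+\kappa_x),\quad c=\sqrt{g\mathsf b},\quad\mathsf b'=\big\langle(1+\underline\kappa_x)^2\big\rangle,\quad m=\int_Q(|\nabla\kappa_1|^2-\kappa^2)+c^2\langle\underline\kappa\,\mathsf k\rangle .$$

The homogenized KdV equation is

$$A_\tau+\frac{3g\mathsf b'}{2c}AA_X+\frac12\Big(\frac{gm}c-\frac{\sigma c}g\Big)A_{XXX}=0.\tag{1.8}$$

For a flat bottom, $\mathsf b=b$, $\mathsf b'=1$ and $m=b^3/3$, which are the classical values.

**Theorem 5 (KdV limit).** *Let $b$ be periodic and $d=1$, and let $A\in C^\infty([0,T_0];H^\infty)$ solve (1.8). With $A$ evaluated at $(0,\varepsilon x)$, set*

$$\eta^\varepsilon=\varepsilon^2A+\varepsilon^3gA_X\mathsf k,\qquad\psi^\varepsilon=\frac gc\Big(\varepsilon\int_0^{\varepsilon x}A(0,X)\,dX+\varepsilon^2A\underline\kappa+\varepsilon^3A_X\underline\kappa_1\Big).$$

*For small $\varepsilon$, any datum in $H^\infty$ with $|(\eta_0,\psi_0)-(\eta^\varepsilon,\psi^\varepsilon)|_{11/2}\le\varepsilon^{7/2}$ generates a solution of (1.1) on $[0,T_0/\varepsilon^3]$. On this interval*

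$$\|\eta-\varepsilon^2A\|_{L^\infty}+\big\|\psi_x-\varepsilon^2\tfrac gc(1+\underline\kappa_x)A\big\|_{L^\infty}\le C\varepsilon^3,$$

*where $A=A(\varepsilon^3t,\varepsilon(x-ct))$.*

Such data exist even when $\int A\ne0$, because derivatives of $H^\infty$ functions are dense in $H^4(\mathbb R)$.

### 1.5. Scheme of the proof

Throughout, $\lesssim$ denotes an inequality with a constant independent of $\varepsilon,\mu,\nu$ and time. In Sections 2–6 the constants are also independent of small $\delta$. Let $R=U-U_a$.

*1.5.1. Energy estimate for time derivatives.* We apply $\partial_t^k$, $k\le3$, to the weak form and test with $\partial_t^{k+1}R$, corrected by the defect. The form $\mathcal B$ drops out by antisymmetry. The commutator is paired with $\partial_t^{k+1}R$, which is not controlled when $k=3$, so we integrate it by parts in time. Every remaining coefficient then carries a time derivative and has size $\mu$.

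*1.5.2. Dirichlet–Neumann estimate.* The two boundary conditions convert each time derivative into $3/2$ spatial derivatives near the surface. No regularity is needed near the bottom.

*1.5.3. Long wave limits.* We construct two-scale approximate solutions with $\mu\sim\varepsilon$ and $\mu\sim\varepsilon^3$, and apply Theorem 3.

### 1.6. The role of surface tension

Around a current $\bar u$, the Hessian of the energy contains the term $\varrho\,\varphi_y\,\bar u\cdot\nabla\eta$. Surface tension absorbs it when $|\bar u|$ is small. Physically, the current is then slower than every linear wave and cannot resonate with the bottom. For $\sigma=0$ short waves are arbitrarily slow, and resonances such as those in [8] appear.

Our theorems allow any fixed $\sigma>0$, but they do not cover $\sigma=0$. They also require the prepared data above, which exclude sizeable free short waves.

## 2. Basic propositions

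We use the following consequence of the local theory of Alazard, Burq and Zuily [1] and the blow-up criterion of de Poyferré and Nguyen [16]. Both allow an arbitrary bottom separated from the surface by a strip.

**Proposition 6.** *Let $(\eta_0,\psi_0)\in H^\infty$ with $\|\eta_0\|_{L^\infty}<\frac12$. Then (1.1) has a unique local solution that is smooth in time with values in $H^\infty$. It continues as long as $\|\eta\|_{L^\infty}\le\frac12$ and $\|\eta\|_{H^{11/2}}+\|\psi\|_{H^5}$ stays bounded.*

The next lemma is Luke's variational principle [14] on the fixed domain.

**Lemma 7.** *If $\eta$ is small, such a solution satisfies (1.2) with $f=0$.*

*Proof.* For $W=(0,\omega)$ this is the variational definition of $G(\eta)\psi=\eta_t$. Next vary $\eta$ by $\zeta$ with $\varphi$ fixed. The surface moves by $\zeta$, and $\phi$ changes by $-\varrho\zeta\phi_y$. By Green's formula the kinetic energy changes by

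$$\int_{\mathbb R^d}\big(\tfrac12|\nabla\phi|^2-\phi_y\,G(\eta)\psi\big)\big|_{y=\eta}\,\zeta\,dx.$$

On the surface, $\phi_y=(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)/(1+|\nabla\eta|^2)$ and $\nabla_x\phi=\nabla\psi-\phi_y\nabla\eta$. So the bracket equals the last two terms of (1.1). The potential energy gives the gravity and curvature terms. ∎

**Lemma 8.** *For $s\geq 1$ we have*

$$|V|_s\lesssim\|V\|_s,\qquad\|\chi\|_{L^2(\mathcal O)}\lesssim\|\underline\chi\|_{L^2}+\|\chi_y\|_{L^2(\mathcal O)}.$$

*There is also a linear extension $\mathsf E$ of surface pairs with $\|\mathsf Ef\|\lesssim|f|_1$.*

*Proof.* For the first bound, take the horizontal Fourier transform and use the one-dimensional trace inequality. For the second, integrate along vertical lines. To define $\mathsf E$, extend the frequencies of $f_2$ below $1$ as constants in $y$, and the remaining ones by $\varrho(y)e^{y|D|}$. ∎

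Since $\dim S\le3$, we also have the following standard facts:

- $H^3(S)\subset L^\infty$ and $H^{3/2}(S)\subset L^4$.
- For $r>\frac32$, $H^r(S)$ is stable under smooth compositions and multiplies $H^{r'}(S)$ for $0\le r'\le r$.
- $W^{5,\infty}(S)$ multiplies $H^{r'}(S)$ for $0\le r'\le5$.

## 3. Equations of $\partial_t^kR$

In Sections 3–6 we assume (1.5) with $\delta$ small. Put

$$R_k=\partial_t^kR,\quad\rho_k=\mathcal DR_k,\quad\xi=\mathcal DU,\quad\xi^a=\mathcal DU_a,\quad N=e_*'(\xi)-e_*'(\xi^a).$$

Let $M_k=\sum_{i\le k}\|R_i\|_{s_i}$, with $M_{-1}=0$ and $M=M_3$. Subtracting (1.2) from the exact equation and differentiating in time gives

$$\mathcal B(R_{k+1}+\partial_t^kf,W)+(R_k,W)+\int_{\mathcal O}\partial_t^kN\cdot\mathcal DW=0.\tag{3.1}$$

Define symmetric matrices and commutators by

$$A_0=\int_0^1e_*''(\xi^a+\lambda\rho_0)\,d\lambda,\qquad A_k=e_*''(\xi)\ \ (k\ge1),\qquad\mathcal C_k=\partial_t^kN-A_k\rho_k .$$

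They vanish for $y<-\frac14$, and $\mathcal C_0=0$.

**Proposition 9.** *Let $0\le k\le3$. If $M_0\le\delta$ and $M_{k-1}\le\delta$, then*

$$\|A_k\|_{L^\infty}\lesssim\delta,\qquad\|A_k\rho_k\|_{H^{s_k-1}}\lesssim\delta\|R_k\|_{s_k},\qquad\|\mathcal C_k\|_{H^{s_k-1}}\lesssim(\mu+M_{k-1})M_{k-1}.\tag{3.2}$$

*If $M\le\delta$, then*

$$\|\partial_tA_k\|_{L^\infty}\lesssim\mu+M,\qquad\|\partial_t\mathcal C_k\|_{L^2}\lesssim(\mu+M)M.\tag{3.3}$$

*Proof.* Since $e_*''(0)=0$, the matrix $e_*''(\xi^a)$ is $O(\delta)$ in $W^{5,\infty}$. The difference $A_k-e_*''(\xi^a)$ is $O(M_0)$ in $H^{9/2}$. This gives the first two bounds of (3.2). The first bound of (3.3) follows from $\|\partial_t\xi^a\|_{L^\infty}\le\mu$ and $\|\rho_1\|_{L^\infty}\lesssim M$.

Expand $\partial_t^kN$ by the chain rule, and write each difference of coefficients as $\rho_0$ times a smooth function of $(\xi^a,\rho_0)$. Every term of $\mathcal C_k$ is then such a smooth function times a product of at least two factors from

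$$\rho_0,\dots,\rho_{k-1},\qquad\partial_t\xi^a,\dots,\partial_t^k\xi^a .$$

At least one factor comes from the first list, and the product has $k$ time derivatives in total. We have $\rho_0\in H^{9/2}$, $\rho_1\in H^3$ and $\rho_2\in H^{3/2}$. The factor $\rho_2$ occurs at most once, and only when $k=3$. The product rules give the last bound of (3.2).

The terms of $\partial_t\mathcal C_k$ have at most four time derivatives in total, and $\rho_4$ does not occur. If a term contains at most one factor from $\{\rho_2,\rho_3\}$, put the highest $\rho_i$ in $L^2$ and the other factors in $L^\infty$. The only other case is $\rho_2\rho_2$, which we bound in $L^4\times L^4$. ∎

## 4. Dirichlet–Neumann operator estimate

We write fields dual to $\mathcal DV$ as $F=(F_0,F_1,F_2,F_3)$, following the four components of $\mathcal DV$.

**Lemma 10.** *Let $s\ge1$ and let $F$ vanish for $y<-\frac14$.*

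*(a) If $(V,W)+\int F\cdot\mathcal DW=0$ for all test pairs $W=(0,\omega)$ with $\underline\omega=0$, then*

$$\|V\|_s\lesssim|V|_s+\|(F_2,F_3)\|_{H^{s-1}(S)}.$$

*(b) If $\mathcal B(Z,W)+(V,W)+\int F\cdot\mathcal DW=0$ for all test pairs with bounded support, then*

$$|Z|_s\lesssim\|V\|_{s+3/2}+\|F\|_{H^{s+1/2}(S)},\qquad\|V\|_{s+3/2}\lesssim\|V\|+|Z|_s+\|F\|_{H^{s+1/2}(S)}.$$

*Proof.* Write $V=(h,\chi)$. In both cases $\Delta\chi=-\operatorname{div}(F_2,F_3)$ in the strip $-1<y<0$, which lies in $\mathcal O$.

For (a), test with the second component of $V-\mathsf EV$. By Lemma 8 this is admissible, and it gives $\|V\|\lesssim|V|_1+\|(F_2,F_3)\|_{L^2}$. The local boundary estimate for the Dirichlet problem in the strip, applied to $\nabla_x\chi$, bounds the horizontal derivatives in $S$. The equation bounds the vertical ones.

For (b), let $Z_1,Z_2$ be the surface values of $Z$. Green's formula gives

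$$Z_1=(\chi_y+F_3)|_{y=0},\qquad(g-\sigma\Delta)h=-Z_2-\int_{-1}^0(F_0-\operatorname{div}F_1)\,dy.\tag{4.1}$$

The first inequality follows by taking traces. Conversely, the gradient of the second identity in (4.1) gives

$$\|\nabla h\|_{H^{s+1/2}}\lesssim\|\nabla Z_2\|_{H^{s-3/2}}+\|F\|_{H^{s+1/2}}.$$

The first identity is a Neumann condition. The local boundary estimate for the Neumann problem gives

$$\|\nabla\chi\|_{H^{s+1/2}(S)}\lesssim\|\nabla\chi\|_{L^2(\mathcal O)}+\|Z_1\|_{H^s}+\|F\|_{H^{s+1/2}}.\qquad∎$$

Applied to (3.1), the identity (4.1) also shows that both components of $R_{k+1}+\partial_t^kf$ have surface values in $L^2$. By Lemma 8,

$$Z^{(k)}:=R_{k+1}+\mathsf E\partial_t^kf$$

is therefore a test pair, and (3.1) extends by density to all test pairs.

**Proposition 11.** *The following hold at each time.*

*(i) If $M\le\delta$, then $M\lesssim\sum_{k\le3}\|R_k\|+\mathfrak f$.*

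*(ii) If $|R|_{11/2}+\mathfrak f$ is at most a small fixed multiple of $\delta$, then $M\lesssim|R|_{11/2}+\mathfrak f$.*

*Proof.* (i) Apply Lemma 10(b) to (3.1) with $s=s_{k+1}$, and use (3.2). For $k\le2$ this gives

$$\|R_k\|_{s_k}\lesssim\|R_k\|+\|R_{k+1}\|_{s_{k+1}}+\mathfrak f+\delta M .$$

Use these inequalities for $k=2,1,0$ in turn, and absorb $\delta M$.

(ii) The last two components of $e'(\xi)$ have the form $\mathbf A\nabla\varphi$, where the matrix $\mathbf A$ depends only on $(y,\eta,\nabla\eta)$. Hence

$$(N_2,N_3)=(\mathbf A-I)\nabla(\varphi-\varphi_a)+(\mathbf A-\mathbf A^a)\nabla\varphi_a .$$

Its $H^{9/2}$ norm is $\lesssim\delta M_0+|R|_{11/2}$. So Lemma 10(a) gives $M_0\lesssim|R|_{11/2}$.

Suppose now that $k\le2$ and $M_k\lesssim|R|_{11/2}+\mathfrak f$, so that $M_k\le\delta$. Lemma 10(b) and (3.2) give $|R_{k+1}|_{s_{k+1}}\lesssim M_k+\mathfrak f$. Apply Lemma 10(a) to (3.1) at level $k+1$:

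$$\|R_{k+1}\|_{s_{k+1}}\lesssim M_k+\mathfrak f+\delta\|R_{k+1}\|_{s_{k+1}} .$$

Absorbing the last term completes the induction. ∎

## 5. Energy estimate for time derivatives

Define

$$\mathcal E=\sum_{k=0}^3\mathcal E_k,\qquad\mathcal E_k=\frac12\|R_k\|^2+\frac12\int A_k\rho_k\cdot\rho_k+\int\mathcal C_k\cdot\rho_k .$$

**Proposition 12.** *As long as $M\le\delta$,*

$$|\mathcal E|\lesssim M^2\lesssim\mathcal E+\mathfrak f^2,\qquad\frac{d\mathcal E}{dt}\lesssim(\mu+M)M^2+M\mathfrak f .$$

*Proof.* By (3.2), $\mathcal E=\frac12\sum\|R_k\|^2+O(\delta M^2)$. Together with Proposition 11(i), this gives the first claim.

Test (3.1) with $W=Z^{(k)}$. The first term is $\mathcal B(Z^{(k)},Z^{(k)})=0$. In the commutator we move the time derivative off $\rho_{k+1}$:

$$\int\mathcal C_k\cdot\rho_{k+1}=\frac d{dt}\int\mathcal C_k\cdot\rho_k-\int\partial_t\mathcal C_k\cdot\rho_k .$$

Since $A_k$ is symmetric, we obtain

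$$\frac{d\mathcal E_k}{dt}=\frac12\int\partial_tA_k\,\rho_k\cdot\rho_k+\int\partial_t\mathcal C_k\cdot\rho_k-(R_k,\mathsf E\partial_t^kf)-\int\partial_t^kN\cdot\mathcal D\mathsf E\partial_t^kf .$$

By (3.3), the first two terms are $\lesssim(\mu+M)M^2$. By (3.2) and Lemma 8, the last two are $\lesssim M\mathfrak f$. ∎

## 6. Uniform regularity

*Proof of Theorem 3.* Take $C_0$ large. Then $\nu\le\mu/C_0\le\delta/C_0$, so Proposition 11(ii) gives $M(0)\lesssim\nu$, and in particular $M(0)<\mu$.

Consider the maximal subinterval of $[0,T_*]$, starting at $0$, on which the solution exists and $M\le\mu$. Put $\bar M(t)=\sup_{[0,t]}M$. Integrating Proposition 12 gives

$$\bar M(t)^2\lesssim\nu^2+\nu\bar M(t)+\mu\int_0^t\bar M^2 .$$

By Gronwall's inequality, $M(t)\le\frac12C_0e^{C_0\mu t}\nu\le\frac\mu2$ once $C_0$ is large enough.

This bound controls $\eta$ in $H^{11/2}$ and $\nabla\psi$ in $H^4$, and it keeps $\|\eta\|_{L^\infty}\lesssim\delta$. The second equation of (1.1) then bounds $\|\psi\|_{L^2}$ on finite intervals. By Proposition 6 and continuity, the subinterval is all of $[0,T_*]$. ∎

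## 7. Two-scale approximate solutions

From now on $b$ is periodic.

### 7.1. The cell problem

**Proposition 13.** *For small $p$, problem (1.3) has a unique small solution $V(p)$. It is a profile, depends smoothly on $p$, and satisfies $V(0)=0$. With $\Sigma=e'(\iota p+\mathcal DV(p))$,*

$$\bar H'(p)=\int_Q(\Sigma_0,\Sigma_2).\tag{7.1}$$

*Moreover $\bar H''(p)$ is positive definite, and (1.4) holds.*

*Proof.* Work in the space of $V\in\mathcal X$ with $\mathcal DV\in H^2(S/\Gamma)$. At $p=0$ and $V=0$, the linearization of (1.3) is the form $(V,W)$ on the cell. It is coercive on $\mathcal X$ by Poincaré's inequality on $\mathbb T$ and on vertical lines. The estimates of Lemma 10 hold on the cell. Since $H^2(S/\Gamma)$ is an algebra and $e_*$ vanishes for $y<-\frac14$, the implicit function theorem applies.

The linearized form

$$\mathcal L_p(V,W)=\int_Qe''(\iota p+\mathcal DV(p))\,\mathcal DV\cdot\mathcal DW$$

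remains coercive for small $p$. Horizontal difference quotients, localized in $y>-1$, therefore give all horizontal derivatives of $V(p)$. The bulk equation gives the vertical ones. The same argument applies to derivatives in $p$. It also shows that $\mathcal L_p(V,\cdot)=\ell$ is solved by a profile whenever the coefficients of $\ell$ are in $L^2$ and smooth for $-1<y\le0$.

Identity (7.1) follows from (1.3). Differentiating once more,

$$\bar H''(p)q\cdot q=\min_{V\in\mathcal X}\int_Qe''\,(\iota q+\mathcal DV)\cdot(\iota q+\mathcal DV).$$

For small $p$ this integral dominates the squared $L^2(S/\Gamma)$ norm of $\iota q+\mathcal DV$. That norm is $\gtrsim|q|^2$, because $h$ and $\nabla_x\chi$ have zero horizontal mean.

Finally, $e$ is even in $\nabla\varphi$ and $V(\bar\eta,0)=0$. So $h(p)=O(|\bar u|^2)$, and $h(p)$ contributes $O(|\bar u|^4)$ to the energy. This proves (1.4). ∎

Differentiating the minimum that defines $\mathsf b(\bar\eta)$ with respect to the level shows that, for $d=1$, $\mathsf b(0)=\mathsf b$ and $\mathsf b'(0)=\mathsf b'$.

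### 7.2. The two-scale equations

Let $V(T,X)=(h,\chi)$ take values in profiles, and let $p=(\bar\eta,\nabla_X\Phi)$. Consider

$$\tilde U=\big(\bar\eta+h,\ \varepsilon^{-1}\Phi+\chi\big)\qquad\text{at }(T,X)=(\varepsilon t,\varepsilon x).$$

Its gradient is the two-scale function

$$\xi=\iota p+\mathcal DV+\varepsilon\big(0,\nabla_X(\bar\eta+h),\nabla_X\chi,0\big),$$

where $\mathcal D$ acts on the cell variables. Put $\Sigma=e'(\xi)$. The two-scale form of (1.2), tested against periodic pairs, is the functional

$$\ell(W)=\mathcal B(\tilde U_t,W)+\int_Q\Sigma\cdot\mathcal DW-\varepsilon\int_Q(\zeta\operatorname{div}_X\Sigma_1+\omega\operatorname{div}_X\Sigma_2),$$

with $\mathcal B$ taken over $\mathbb T$. Constant pairs give $\ell(0,1)=-\varepsilon m_1$ and $\ell(1,0)=m_2$, where

$$m_1=\bar\eta_T+\operatorname{div}_X\int_Q\Sigma_2,\qquad m_2=\Phi_T+\int_Q(\Sigma_0-\varepsilon\operatorname{div}_X\Sigma_1).\tag{7.2}$$

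On $\mathcal X$, the condition $\ell=0$ reads

$$\int_Q\Sigma\cdot\mathcal DW=\varepsilon\int_Q(\zeta\operatorname{div}_X\Sigma_1+\omega\operatorname{div}_X\Sigma_2)-\varepsilon\mathcal B(V_T,W).\tag{7.3}$$

We call a two-scale quantity $O(\varepsilon^n)$ if it and all its $(T,X)$-derivatives are bounded by $C\varepsilon^n$ in $L^2_X$, uniformly in $T$. The values are measured in $L^2(Q)$ and in every $H^r$ norm on $\{y>-\frac34\}$. For profiles we apply this to $\mathcal DV$, and for functionals to their coefficients.

Substituting $X=\varepsilon x$ into an $O(\varepsilon^n)$ quantity gives a function of size $C\varepsilon^{n-d/2}\le C\varepsilon^{n-1}$ in the corresponding physical norms. To see this, use the Sobolev embedding in $X$ and sum over cells.

**Lemma 14.** *Suppose $p$ and $V$ are $O(1)$, $\xi$ is small in $L^\infty(S)$, and (7.3) holds up to an $O(\varepsilon^8)$ functional. Then there is an approximate solution $U_a=\tilde U+(0,\varphi')$, with $\underline{\varphi'}=0$, whose defect is*

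$$f=(\varepsilon m_1,m_2)(\varepsilon t,\varepsilon x)+f'.$$

*For all $k$ and $s$, $\|\partial_t^k(0,\varphi')\|_s+|\partial_t^kf'|_s\le C_{k,s}\varepsilon^7$.*

*Proof.* Let $\ell(X)$ be a functional on periodic pairs, represented as

$$\ell(W)=\int_Q(F\cdot\mathcal DW+F'\omega)+\langle F''\underline\omega\rangle.$$

Associate with it the physical functional

$$\int_{\mathcal O}\big(F\cdot\mathcal DW+F'\omega+\varepsilon\zeta\operatorname{div}_XF_1+\varepsilon\omega\operatorname{div}_XF_2\big)+\int_{\mathbb R^d}F''\underline\omega,$$

with coefficients evaluated at $X=\varepsilon x$. This does not depend on the representation of $\ell$. Indeed, for coefficients proportional to $e^{ik\cdot X}$ it equals $|\mathbb T|$ times the cell functional applied to the periodization of $e^{i\varepsilon k\cdot x}W$. The general case follows by Fourier transform in $X$.

For the functional $\ell$ of §7.2, the physical functional is exactly the left side of (1.2) evaluated at $\tilde U$. Split each periodic pair into a constant pair and an element of $\mathcal X$. The left side of (1.2) then becomes

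$$\mathcal B\big((\varepsilon m_1,m_2),W\big)+\mathcal F(W).$$

The coefficients of $\mathcal F$ and all their time derivatives are bounded by $C\varepsilon^7$, in $L^2(\mathcal O)$ and in every $H^r(\{y>-\frac34\})$.

Using Lax–Milgram and Lemma 8, solve

$$\int_{\mathcal O}\mathbf A\nabla\varphi'\cdot\nabla\omega=-\mathcal F(0,\omega)\quad\text{whenever }\underline\omega=0,\qquad\underline{\varphi'}=0 .$$

Here $\mathbf A$ is the matrix from Proposition 11, evaluated at the first component of $\tilde U$. It is uniformly elliptic and has bounded derivatives of all orders. Differentiation in time and local regularity give the bound on $\varphi'$.

Adding $(0,\varphi')$ to $\tilde U$ does not change the $\mathcal B$ term. The new remainder is still bounded by $C\varepsilon^7$, and it vanishes on every $(0,\omega)$ with $\underline\omega=0$. By Green's formula in $S$, it equals $\mathcal B(f',W)$ with $f'$ as claimed. ∎

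## 8. Shallow water limit

*Proof of Theorem 4.* We solve (7.3) and $m_1=m_2=0$ order by order, with

$$(\bar\eta,\Phi,V)=\sum_{k=0}^7\varepsilon^k(\bar\eta_k,\Phi_k,V_k),\qquad p_k=(\bar\eta_k,\nabla_X\Phi_k).$$

At order zero, (7.3) gives $V_0=V(p_0)$. By (7.1), the equations $m_1=m_2=0$ become (1.6). We take the given solution.

Let $k\ge1$. The coefficient of $\varepsilon^k$ in $\Sigma$ is $e''(\iota p_0+\mathcal DV_0)(\iota p_k+\mathcal DV_k)$ plus terms of lower index. So (7.3) is a linear cell problem for $\mathcal L_{p_0}$. Its solution is $V_k=V'(p_0)p_k+V_k^*$, where the profile $V_k^*$ is already known. The macroscopic equations at this order are

$$\partial_T\bar\eta_k+\operatorname{div}_X\big(\bar H''(p_0)p_k\big)_{\bar u}=S_{k,1},\qquad\partial_T\Phi_k+\big(\bar H''(p_0)p_k\big)_{\bar\eta}=S_{k,2},$$

with known sources in $C^\infty([0,T_0];H^\infty)$.

Taking the gradient of the second equation gives a linear hyperbolic system for $p_k$, symmetrized by $\bar H''(p_0)>0$. Solve it on $[0,T_0]$ with zero data, and recover $\Phi_k$ by integrating in time.

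By Taylor's formula, all remainders are $O(\varepsilon^8)$. Lemma 14 then gives an approximate solution on $[0,T_0/\varepsilon]$ with $\mathfrak f\lesssim\varepsilon^7$. Its gradient is $\iota p_0+\mathcal DV(p_0)$ up to an error $C\varepsilon$ in $W^{5,\infty}(S)$. Since $V(0)=0$, the first condition in (1.5) holds when $\delta_0$ and $\varepsilon$ are small. Each time derivative gains a factor $\varepsilon$, so the second holds with $\mu=C\varepsilon$.

Take $V_1,V_2$ at $T=0$ as the profiles in the statement. The omitted terms of $U_a(0)$ have norm $\lesssim\varepsilon^{3-d/2}\le\varepsilon^2$, so $\nu\lesssim\varepsilon^{3/2}$. The product $\mu T_*$ is independent of $\varepsilon$, and $\nu/\mu\to0$. So Theorem 3 applies for small $\varepsilon$ and gives $M\lesssim\varepsilon^{3/2}$. The Sobolev embedding concludes the proof. ∎

## 9. KdV limit

*Proof of Theorem 5.* We now let $X$ denote $\varepsilon(x-ct)$ and put $\tau=\varepsilon^3t$, so that $\partial_T=-c\partial_X+\varepsilon^2\partial_\tau$. We replace $p$ by $\varepsilon^2p$.

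**Step 1: the cell equation.** For given $p(\tau,X)$, we solve (7.3) up to $O(\varepsilon^8)$ by

$$V=\varepsilon^2\sum_{k=0}^5\varepsilon^kV_k[p].$$

Each order is a linear cell problem for $\mathcal L_0$. Each $V_k[p]$ is a polynomial in $p$ and its derivatives, with profiles as coefficients. By (1.7), the first two terms are

$$V_0=(0,\bar u\kappa),\qquad V_1=\bar u_X\,(c\,\mathsf k,\ \kappa_1).\tag{9.1}$$

The potential $\chi_2$ in the linear part of $V_2$ satisfies

$$\int_Q(\nabla\chi_2+\bar u_{XX}\kappa_1\mathbf e_1)\cdot\nabla\omega=\bar u_{XX}\Big[\int_Q(\partial_x\kappa_1+\kappa)\,\omega-c^2\langle\mathsf k\,\underline\omega\rangle\Big]\tag{9.2}$$

whenever $\langle\underline\omega\rangle=0$.

**Step 2: the fluxes.** By (7.2), the macroscopic equations are conservation laws for $p$. Their flux is $\big(\int_Q\Sigma_2,\ \int_Q(\Sigma_0-\varepsilon\partial_X\Sigma_1)\big)$. After division by $\varepsilon^2$, its linear part is

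$$\Big(\int_Q(\bar u+\chi_x+\varepsilon\chi_X),\ \ g\bar\eta-\varepsilon^2\sigma\bar\eta_{XX}\Big),$$

where $\chi$ is the linear part of the potential in $\varepsilon^{-2}V$. We compute the first component using the identity $\int_Q\nabla\chi\cdot\nabla\kappa=-\int_Q\chi_x$, which follows from (1.7).

- At order $1$ it is $\mathsf b\bar u$.
- At order $\varepsilon$ it is $\bar u_X\int_Q(\partial_x\kappa_1+\kappa)$. This vanishes, by the choice $\omega=\kappa$ in the equation for $\kappa_1$.
- At order $\varepsilon^2$ it is $\int_Q(\partial_x\chi_2+\bar u_{XX}\kappa_1)$.

For the last term, the choice $\omega=\kappa$ in (9.2) gives

$$\int_Q(\partial_x\chi_2+\bar u_{XX}\kappa_1)=\bar u_{XX}\Big[\int_Q\big((1+\kappa_x)\kappa_1-\kappa\,\partial_x\kappa_1-\kappa^2\big)+c^2\langle\underline\kappa\,\mathsf k\rangle\Big].$$

Taking $\omega=\kappa_1$ in the equation for $\kappa_1$ shows that the bracket equals $m$.

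The leading quadratic terms contain no $X$-derivatives. By (7.1) they come from the cubic part $\frac12\mathsf b'\bar\eta\bar u^2$ of $\bar H$. Therefore

$$\varepsilon^{-2}(m_1,\partial_Xm_2)=(\mathsf L-c)p_X+\varepsilon^2\big(p_\tau+\partial_X\mathcal F_2[p]\big)+\varepsilon^3\partial_X\mathcal F_3[p]+O(\varepsilon^4).\tag{9.3}$$

Here $\mathcal F_3[p]$ is a polynomial in $p$ and its derivatives without constant term, and

$$\mathsf Lp=(\mathsf b\bar u,\ g\bar\eta),\qquad\mathcal F_2[p]=\big(m\bar u_{XX}+\mathsf b'\bar\eta\bar u,\ -\sigma\bar\eta_{XX}+\tfrac12\mathsf b'\bar u^2\big).$$

**Step 3: the macroscopic expansion.** The eigenvectors of $\mathsf L$ are $\mathbf r_\pm=(1,\pm g/c)$, with eigenvalues $\pm c$. The $\mathbf r_+$ component of a vector $(v_1,v_2)$ is $\frac12(v_1+cv_2/g)$. Take

$$p=(A+\varepsilon B)\,\mathbf r_++(\varepsilon^2B_2+\varepsilon^3B_3)\,\mathbf r_- .$$

The terms of order $1$ and $\varepsilon$ in (9.3) vanish.

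At order $\varepsilon^2$, the $\mathbf r_+$ component is exactly (1.8). The $\mathbf r_-$ component is a total $X$-derivative. It vanishes if $2cB_2$ equals the $\mathbf r_-$ component of $\mathcal F_2[A\mathbf r_+]$.

At order $\varepsilon^3$, the $\mathbf r_+$ component is the linearization of (1.8) around $A$, applied to $B$, plus a known $H^\infty$ source. We solve this equation on $[0,T_0]$ with $B(0)=0$ by the usual energy estimates. The $\mathbf r_-$ component is again a total derivative, and it determines $B_3\in H^\infty$ algebraically.

Let $\Phi$ be the primitive in $X$ of $\varepsilon^2\bar u$ that vanishes at $X=0$. We have shown that $m_1$ and $\partial_Xm_2$ are $O(\varepsilon^6)$.

**Step 4: stability.** The seminorm $|f|_4$ involves only the gradient of $f_2$. So Lemma 14 gives an approximate solution on $[0,T_0/\varepsilon^3]$ with $\mathfrak f\lesssim\varepsilon^{7-1/2}$. Hence

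$$\sup\mathfrak f+\int_0^{T_0/\varepsilon^3}\mathfrak f\,dt\lesssim\varepsilon^{7/2}.$$

Its gradient has size $\varepsilon^2$ in $W^{5,\infty}(S)$, and each time derivative gains a factor $\varepsilon$. Thus (1.5) holds with $\mu=C\varepsilon^3$ for small $\varepsilon$.

By (9.1) and $B(0)=0$, we have $|U_a(0)-(\eta^\varepsilon,\psi^\varepsilon)|_{11/2}\lesssim\varepsilon^{4-1/2}$. So $\nu\lesssim\varepsilon^{7/2}$. Again $\mu T_*$ is independent of $\varepsilon$ and $\nu/\mu\to0$. Theorem 3 gives existence on $[0,T_0/\varepsilon^3]$ with $M\lesssim\varepsilon^{7/2}$. The surface values $\eta_a$ and $\partial_x\psi_a$ differ from the stated leading terms by at most $C\varepsilon^3$ in $L^\infty$, which completes the proof. ∎
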